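\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Uc}{\mathcal{U}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ONE}{\mathbf{1}}
\newcommand{\wb}{\overline}
\newcommand{\bpf}[1][Proof]{{\noindent {\sc #1: }}}
\newcommand{\epf}{{{\hspace{4 ex} $\Box$ \smallskip}}}

\title{Delocalization and a Pinning Threshold for Directed Polymers in a Random Potential}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study directed polymers in $\R^d$ whose potential is a space-time random background plus a defect concentrated near a line. A strong defect captures the polymer. It was predicted in the 1990s that for $d>1$ a weak defect does not, however strong the background is.

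We prove this prediction in every dimension $d\ge3$, for Gaussian, Poissonian and more general backgrounds. Our bound on the threshold is uniform in the temperature and holds at zero temperature too. Below it, the defect changes the free energy by $O(1)$ and is visited $O(1)$ times. The same is true for $d=2$ in a fractional Brownian background. We also prove an exact comparison inequality: at positive temperature, no homogeneous background can lower the threshold of a defect whose profile is a mixture of centered Gaussians.
\end{abstract}

\section{Introduction}

This paper asks how strong a defect has to be in order to localize a directed polymer.

Bakhtin and Khanin~\cite{BK10} considered a lattice polymer in the potential $V(x)\eps_t$, where the $\eps_t$ are independent random signs and $V$ has a high peak at the origin. They showed that the peak makes the system behave as if space were compact. The Feynman--Kac cocycle has an attracting localized eigenfunction, and there is exactly one localized infinite volume Gibbs measure. The noise in that model is a single sign per time step; see~\cite{BKMV} for later work on such product potentials.

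We keep the peak and add the noise of the usual polymer model, which varies in space as well as in time. The potential is then
\[
F_t(x)+W_t(x),\qquad t\in\Z,\ x\in\R^d,
\]
where the \emph{background} $F$ is random and homogeneous, and the \emph{defect} $W$ is supported near a line. We work in continuous space with quadratic kinetic energy. This is the polymer associated with the randomly kicked Burgers and Hamilton--Jacobi equations~\cite{Bak16,BL19,BK18}.

For $F=0$ the answer is classical, see~\cite{Gia07}. At positive temperature, every attractive defect localizes the polymer if $d\le2$. If $d\ge3$, there is a threshold, which tends to zero with the temperature. At zero temperature, every attractive defect localizes in every dimension.

With a background, this is the problem of a columnar defect in a disordered medium. Tang and Lyuksyutov~\cite{TL93}, Balents and Kardar~\cite{BaKa94}, and Hwa and Nattermann~\cite{HN95} predicted that there is no threshold for $d=1$ and a positive one for $d>1$, also at strong disorder. The case $d=1$ is the slow bond problem. Basu, Sidoravicius and Sly~\cite{BSS} solved it for exponential and Poissonian last passage percolation by showing that an arbitrarily weak defect changes the time constant. High temperature estimates for $d=1$ are given in~\cite{AY15}, and a positive threshold for a different planar growth model is found in~\cite{BSV10}.

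For $d\ge3$, a positive threshold follows from the annealed bound as long as the quenched and annealed free energies of the background coincide. To our knowledge, it has not been established in any dimension at strong disorder or at zero temperature. The difficulty is that the polymer may choose its visits to the defect after inspecting the background. Long excursions have large random weights, and their annealed average is exponentially too big.

Our first theorem gives a positive threshold for all $d\ge3$ and all temperatures. At zero temperature this threshold is created entirely by the disorder. Our second theorem is an exact comparison between the polymer in an arbitrary homogeneous background and the free Gaussian walk.

Both proofs rest on the invariance of the background under shears, a standard tool in this model~\cite{Bak16,BL19}. The first proof also perturbs the environment at a controlled cost. This idea is familiar from lower bounds on wandering exponents~\cite{LNP96,Wut98}, and it is used together with shears in~\cite{DEHP}. The new point is an estimate for arbitrarily many visits at once, made in the presence of the defect and with constants that do not depend on the temperature. The second proof uses a version for random fields of an inequality that, on finite sets, follows from the maximum diversity theorem of Leinster and Meckes~\cite{LM16}.

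We do not settle the prediction for $d=2$ with a short-range background. There we show only that the binding energy is smaller than every power of the strength of the defect. Our method does not apply to lattice walks.

The rest of this section contains the setting and the two theorems. Section~\ref{sec:main} is devoted to the main lemma. The theorems are proved in Sections~\ref{sec:thm1} and~\ref{sec:thm2}, and the auxiliary lemmas in Section~\ref{sec:aux}.

\subsection{The pinning threshold}

We write $|\cdot|$ for the Euclidean norm. Let $\Cc$ be the set of continuous functions $f:\R^d\to\R$ with $f(x)=o(|x|^2)$ at infinity. Additive constants in the potential affect none of our statements, so we define shifts by
\[
\tau_yf=f(\cdot+y)-f(y).
\]
Expectation over the background is denoted by $\EE$. We use two conditions. The second one depends on a parameter $h\in[0,1)$ and says that one can insert a bump into the background.

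\medskip
\noindent{\bf Condition A.} The $F_t$, $t\in\Z$, are i.i.d.\ random elements of $\Cc$, and the law of $\tau_yF_1$ does not depend on $y\in\R^d$.

\medskip
\noindent{\bf Condition B($h$).} For all $A,\rho\ge1$ there are a number $R$ and a random element $\psi$ of $\Cc$, defined jointly with $F_1$, with the following properties. Almost surely,
\begin{equation}\label{eq:bump}
\psi(x)\ge0\quad\text{for }|x|\le\rho,\qquad \psi(x)\le-A|x|^h\quad\text{for }|x|\ge R.
\end{equation}
The law of $\tau_0(F_1+\psi)$ has a density with respect to the law of $\tau_0F_1$, and all moments of this density are finite.

\medskip
Neither condition restricts the amplitude of the background.

\begin{lemma}\label{lm:examples}
Conditions A and B($h$) hold for i.i.d.\ copies of the following fields:
\begin{enumerate}
\item a continuous stationary Gaussian field whose covariance is nonnegative, is not identically zero, and tends to zero at infinity, with $h=0$;
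\item the shot noise $\sum_j\varphi(\cdot-x_j)$, where $(x_j)$ is a homogeneous Poisson process and $\varphi\ge0$ is continuous, compactly supported and not identically zero, with $h=0$;
\item a fractional Brownian field with Hurst index $\mathsf H\in(0,1)$, with any $h\in(0,\mathsf H)$.
\end{enumerate}
\end{lemma}

The proof is in Section~\ref{sec:aux}.

A \emph{path} is a point $\gamma=(\gamma_1,\dots,\gamma_n)\in\R^{dn}$. We always fix $\gamma_0=a$. For a \emph{free end} we put $n'=n$. For a \emph{bridge} we also fix $\gamma_{n+1}=b$ and put $n'=n+1$. Given bounded continuous functions $W_t$, we set
\[
K(\gamma)=\frac12\sum_{t=1}^{n'}|\gamma_t-\gamma_{t-1}|^2,\qquad
H^W(\gamma)=\sum_{t=1}^n(F_t+W_t)(\gamma_t)-K(\gamma).
\]
At temperature $\kappa>0$, the free energy and the Gibbs measure are
\[
G^W=\kappa\ln\int e^{H^W(\gamma)/\kappa}d\gamma,\qquad
\mu^W(d\gamma)=e^{(H^W(\gamma)-G^W)/\kappa}d\gamma,
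\]
and $\langle f\rangle_W$ is the integral of $f$ with respect to $\mu^W$.

At temperature $\kappa=0$ we put $G^W=\max H^W$. We let $\mu^W(E)=1$ if the set $E$ contains a maximizer of $H^W$, and $\mu^W(E)=0$ otherwise. We let $\langle f\rangle_W$ be the supremum of $f$ over all maximizers. All the sets $E$ that we use are $\sigma$-compact, so $\mu^W(E)$ is measurable.

For every $\kappa\ge0$, the map $W\mapsto G^W$ is increasing and convex, and
\begin{equation}\label{eq:tangent}
\Big\langle\sum_tW'_t(\gamma_t)\Big\rangle_W\le G^{W+W'}-G^W\le\Big\langle\sum_tW'_t(\gamma_t)\Big\rangle_{W+W'}.
\end{equation}

Let $(z_t)$ be any deterministic sequence in $\R^d$; a straight line corresponds to $z_t\equiv0$. We call $W$ a \emph{defect of radius $r$ and strength $\Lambda$} along $(z_t)$ if the $W_t$ are deterministic, continuous, and satisfy
\[
|W_t(x)|\le\Lambda\ONE_{\{|x-z_t|\le r\}}.
\]
Random defects independent of $F$ are covered by conditioning. We count visits by
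\[
L_r(\gamma)=\#\{t\in\{1,\dots,n\}:\ |\gamma_t-z_t|\le r\}.
\]

\begin{theorem}\label{thm:threshold}
Assume Conditions A and B($h$), and fix $r>0$. The constants below do not depend on $\kappa\ge0$, on $n$, on the boundary condition, or on $(z_t)$.
\begin{enumerate}
\item Let $d+h>2$; this includes every $d\ge3$. There are $\Lambda_0>0$ and $C$ such that every defect of radius $r$ and strength $\Lambda_0$ satisfies
\[
\EE\,2^{|G^W-G^0|}\le C.
\]
Moreover, for every $r'>0$ there is $C(r')$ such that all these defects satisfy
\[
\EE\langle L_{r'}\rangle_W\le C(r').
\]
\item Let $d=2$ and $h=0$. For every $p>1$ there is $C_p$ such that every defect of radius $r$ and strength $\Lambda\in(0,1]$ satisfies
\[
\EE|G^W-G^0|\le C_p(1+n\Lambda^p).
\]
\end{enumerate}
\end{theorem}

We prove this theorem in Section~\ref{sec:thm1}. To state the resulting phase transition, let $V\ge0$ be continuous and compactly supported, with $V(0)>0$. Let
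\[
W_t(x)=\Lambda V(x)\eps_t,
\]
where either $\eps_t\equiv1$ or, as in~\cite{BK10}, the $\eps_t$ are independent fair signs, independent of $F$. For $a=0$ and a free end, the \emph{binding energy} is
\[
e_\kappa(\Lambda)=\limsup_{n\to\infty}\frac1n\EE(G^W-G^0),
\]
where the signs are averaged as well.

\begin{corollary}\label{cor:transition}
Let $d\ge3$, and let the background be as in part 1 or 2 of Lemma~\ref{lm:examples}. For every $\kappa\ge0$ there is $\Lambda_c(\kappa)\in(0,\infty)$ such that $e_\kappa(\Lambda)=0$ for $0\le\Lambda\le\Lambda_c(\kappa)$, and $e_\kappa(\Lambda)>0$ for $\Lambda>\Lambda_c(\kappa)$. Moreover, $\inf_{\kappa\ge0}\Lambda_c(\kappa)>0$.
\end{corollary}

\begin{remark}
A weak defect produces no localized thermodynamic limit. In the setting of part 1, let $\kappa>0$ and $z_t\equiv0$. Suppose that the bridge measures on the time intervals $[-n,n]$ converge weakly to $\mu$, almost surely along some deterministic subsequence. By Fatou's lemma, $\EE\sum_{t\in\Z}\mu\{|\gamma_t|<r'\}\le C(r')$ for all $r'$. Hence $\mu$-almost every path escapes to infinity in both time directions.
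\end{remark}

\begin{remark}
Condition B cannot be dropped, as the case $F=0$, $\kappa=0$ shows. For $d=2$, part 1 applies to a fractional Brownian background of any amplitude. Such a background therefore destroys the bound state that a weak attractive defect has when $F=0$.
\end{remark}

\subsection{Gaussian domination}

At positive temperature there is an exact inequality that needs only Condition~A. Let $\kappa>0$ and $a=0$, and for a bridge let $b=0$. Let $\E$ denote the expectation for the path when $F=W=0$, that is, for a Gaussian random walk or bridge.

Let $\Mc$ be the class of functions $f(\gamma)=\int e^{-q(\gamma)}\,\Pi(dq)$, where $\Pi$ is a finite positive measure on the set of nonnegative quadratic forms on $\R^{dn}$. We consider profiles
\begin{equation}\label{eq:profile}
V(x)=\int_{(0,\infty)}e^{-s|x|^2}\pi(ds),
\end{equation}
where $\pi$ is a finite positive measure. Examples are $e^{-|x|^2}$ and $(1+|x|^2)^{-p}$, $p>0$. For $\Lambda\ge0$ we put
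\[
\Xi_n=\exp\Big(\frac\Lambda\kappa\sum_{t=1}^nV(\gamma_t)\Big).
\]

\begin{theorem}\label{thm:domination}
Assume Condition A. In every dimension,
\begin{equation}\label{eq:domination}
\EE\langle f\rangle_0\le\E f,\qquad f\in\Mc.
\end{equation}
If $V$ has the form~\eqref{eq:profile} and the $W_t$ are continuous with $|W_t|\le\Lambda V$, then
\begin{equation}\label{eq:comparison}
\EE\,e^{|G^W-G^0|/\kappa}\le\E\,\Xi_n.
\end{equation}
If, in addition, $d\ge3$, the end is free, and $\sup_n\E\,\Xi_n<\infty$, then $\mu^W\{|\gamma_n|\le r\}\to0$ in probability for every $r$.
\end{theorem}

We prove this theorem in Section~\ref{sec:thm2}.

\begin{remark}
For $F=0$ and $W_t=\Lambda V$, both inequalities are equalities. So the binding energy in any background is at most the binding energy without one, and the threshold can only move up.
\end{remark}

\begin{remark}
The law of $\gamma_n$ under $\mu^W$ is the normalized solution of the parabolic problem started from a point source. Under the assumptions of the last claim, it cannot be attracted in $L^1$ to a stationary family of probability densities. This rules out an attracting localized eigenfunction like the one found for strong defects in~\cite{BK10}.
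\end{remark}

\section{Main delocalization lemma: the defect vs.\ its sheared copies}\label{sec:main}

In this section we assume Conditions A and B($h$). Fix $\rho\ge1$ and $m\in\N$, and let the $W_t$ be continuous with
\begin{equation}\label{eq:W}
0\le W_t(x)\le\frac1m\ONE_{\{|x-z_t|\le\rho\}}.
\end{equation}
A time $t\in\{1,\dots,n\}$ is a \emph{contact} of $\gamma$ if $|\gamma_t-z_t|\le\rho$.

For a set $T=\{t_1<\dots<t_k\}\subset\{1,\dots,n\}$, put $t_0=0$, $t_{k+1}=n+1$, and $\Delta_i=t_i-t_{i-1}$. Let $E_T$ be the set of paths with the following two properties:
\begin{enumerate}
\item the times $t_1,\dots,t_k$ are contacts;
\item each of the $k+1$ intervals $(t_{i-1},t_i]$ contains at most $2m$ contacts.
\end{enumerate}
For a free end, let $i_*=k+1$. For a bridge, let $i_*$ be an index for which $\Delta_i$ is largest.

\begin{lemma}\label{lm:main}
Let $0<\sigma<d/(2-h)$. There is $C_0\ge1$, depending only on $\sigma$, $\rho$, $h$, $d$ and the law of $F_1$, such that for all $T$
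\[
\EE\,\mu^W(E_T)\le C_0^{k+1}\prod_{i\ne i_*}\Delta_i^{-\sigma}.
\]
In particular, $C_0$ does not depend on $m$ or $\kappa$.
\end{lemma}

The plan is to compare the defect with many sheared copies of it, each carrying a penalty at the times $t_i$. Because of the penalties, a path that follows one copy is even better for every other copy. Hence at most one copy can attract its own polymer. All copies have the same law, so each does this with small probability. Finally, Condition B removes the penalties.

We need a supply of shears. The following counting lemma is proved in Section~\ref{sec:aux}.

\begin{lemma}\label{lm:frames}
For every $\ell\ge1$ there is a finite set $\Uc\subset(\ell\Z^d)^{k+1}$ containing $0$ such that:
\begin{enumerate}
\item $|u_i-u_i'|\le2\sqrt d\,\Delta_i^{1/(2-h)}$ for all $u,u'\in\Uc$ and all $i$;
\item for all $u\in\Uc$, $u_{k+1}=0$ in the case of a free end, and $\sum_iu_i=0$ in the case of a bridge;
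\item $\#\Uc\ge(3\ell)^{-d(k+1)}\prod_{i\ne i_*}\Delta_i^{d/(2-h)}$.
\end{enumerate}
\end{lemma}

\bpf[Proof of Lemma~\ref{lm:main}]
We may assume $k\ge1$.

\smallskip
\emph{Step 1: the penalties.} Apply Condition B with $A=50d\rho$. This gives $R$, $\psi$ and a density $g$. The functions in $\Cc$ that satisfy~\eqref{eq:bump} form a Borel space. By the transfer theorem~\cite[Theorem 6.10]{Kal02}, there is a measurable map $\Psi$ from $\Cc\times[0,1]$ to this space with the following property. If $f$ has the law of $\tau_0(F_1+\psi)$, and $\xi$ is uniform on $[0,1]$ and independent of $f$, then $(f,\Psi(f,\xi))$ has the law of $(\tau_0(F_1+\psi),\psi)$. In particular,
\begin{equation}\label{eq:debump}
f-\Psi(f,\xi)\ \text{ has the law of $F_1$, up to an additive constant.}
\end{equation}
When $\psi$ is deterministic, as in the Gaussian examples, one can take $\Psi\equiv\psi$.

Let $\xi_1,\dots,\xi_k$ be independent uniform variables, independent of $F$; we include them in $\EE$. Put $\zeta_0=a$ and $\zeta_i=z_{t_i}$ for $1\le i\le k$. Put $\zeta_{k+1}=b$ for a bridge and $\zeta_{k+1}=0$ for a free end. For $1\le i\le k$ and $y\in\R^d$, define
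\[
\psi_{i,y}=\Psi(\tau_{\zeta_i+y}F_{t_i},\xi_i).
\]
Each of these functions satisfies~\eqref{eq:bump}.

\smallskip
\emph{Step 2: the sheared copies.} Let $\ell=2\max(R,\rho)+1$, and take $\Uc$ from Lemma~\ref{lm:frames}. For $u\in\Uc$, put $y_0=0$ and $y_i=u_1+\dots+u_i$. Let $Y=(Y_t)$ be linear on each $[t_{i-1},t_i]$, with $Y_{t_i}=y_i$. Then $Y_0=0$, and $Y_{n+1}=0$ for a bridge, so adding $Y$ to a path preserves the boundary condition. Define
\[
E_u=E_T+Y,\qquad c(u)=\sum_{i=1}^{k+1}\frac{(\zeta_i-\zeta_{i-1})\cdot u_i}{\Delta_i},
\]
and
\begin{align*}
H_u(\gamma)={}&\sum_{t=1}^n\big(F_t(\gamma_t)+W_t(\gamma_t-Y_t)\big)-K(\gamma-Y)\\
&-\sum_{i=1}^k\psi_{i,y_i}(\gamma_{t_i}-\zeta_i-y_i)-c(u).
\end{align*}
Define $p_u$ from $H_u$ and $E_u$ in the same way as $\mu^W(E)$ is defined from $H^W$ and $E$.

Substitute $\gamma=\eta+Y$. Up to a term that does not depend on $\eta$, the function $H_u(\eta+Y)$ equals $H_0(\eta)$ computed from the fields $\tau_{Y_t}F_t$ instead of $F_t$. By Condition A,
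\begin{equation}\label{eq:samelaw}
\EE p_u=\EE p_0,\qquad u\in\Uc.
\end{equation}

\smallskip
\emph{Step 3: comparison of two copies.} We claim that for every realization,
\begin{equation}\label{eq:key}
H_u(\gamma)>H_{u'}(\gamma)\qquad\text{if }u\ne u'\text{ and }\gamma\in E_{u'}.
\end{equation}
Let $Y'$ and $y_i'$ correspond to $u'$, and put
\[
\eta=\gamma-Y'\in E_T,\qquad S_i=y_i-y_i',\qquad s_i=u_i-u_i'=S_i-S_{i-1}.
\]
Write $[x]=|x|^h$ for $x\ne0$, and $[0]=0$. This function is subadditive. Let
\[
J=\{i\in\{1,\dots,k\}:\ S_i\ne0\},\qquad \Sigma=\sum_{i=1}^k[S_i].
\]
By part 2 of Lemma~\ref{lm:frames}, the set $J$ is nonempty. Nonzero vectors of $\ell\Z^d$ have norm at least $1$, so $\Sigma\ge\#J\ge1$. Also $S_0=0$, and either $s_{k+1}=0$ or $S_{k+1}=0$. Therefore
\begin{equation}\label{eq:sumsi}
\sum_{i=1}^{k+1}[s_i]\le2\Sigma.
\end{equation}
The terms $F_t(\gamma_t)$ cancel in $H_u(\gamma)-H_{u'}(\gamma)$. We estimate the other three contributions.

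\emph{The defect.} We have $Y=Y'$ on $(t_{i-1},t_i]$ unless $i\in J$ or $i-1\in J$. So there are at most $2\#J$ intervals on which the defect terms do not cancel. On each of them, $W_t(\gamma_t-Y_t)\ge0$, while the sum of the terms $W_t(\eta_t)$ is at most $2$ by~\eqref{eq:W} and the definition of $E_T$. The contribution is at least $-4\Sigma$.

\emph{The kinetic energy.} Since $Y-Y'$ is linear on each interval, the expression $K(\gamma-Y')-K(\gamma-Y)-c(u)+c(u')$ equals
\[
\sum_{i:\,s_i\ne0}\left(\frac{\big((\eta_{t_i}-\zeta_i)-(\eta_{t_{i-1}}-\zeta_{i-1})\big)\cdot s_i}{\Delta_i}-\frac{|s_i|^2}{2\Delta_i}\right).
\]
For a free end, the index $k+1$ does not occur in this sum. For all indices that do occur, $|\eta_{t_j}-\zeta_j|\le\rho$ for $j=i-1,i$, and $|s_i|\le|s_i|^2$. Part 1 of Lemma~\ref{lm:frames} gives $|s_i|^{2-h}\le4d\Delta_i$, that is, $|s_i|^2/\Delta_i\le4d[s_i]$. By~\eqref{eq:sumsi}, the contribution is at least
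\[
-\big(2\rho+\tfrac12\big)\cdot4d\cdot2\Sigma\ge-20d\rho\,\Sigma.
\]

\emph{The penalties.} For $i\notin J$ the two penalties coincide. For $i\in J$, put $x=\eta_{t_i}-\zeta_i$, so that $|x|\le\rho$. Since $|S_i|\ge\ell$, we have $|x-S_i|\ge|S_i|/2\ge R$. By~\eqref{eq:bump},
\[
\psi_{i,y_i'}(x)-\psi_{i,y_i}(x-S_i)\ge A\,(|S_i|/2)^h\ge\tfrac A2[S_i].
\]
The contribution is at least $25d\rho\,\Sigma$.

In total, $H_u(\gamma)-H_{u'}(\gamma)\ge(5d\rho-4)\Sigma>0$, which proves~\eqref{eq:key}.

\smallskip
\emph{Step 4: at most one copy succeeds.} We show that
\begin{equation}\label{eq:sum}
\sum_{u\in\Uc}p_u\le1.
\end{equation}
The sets $E_u$ are disjoint, because a common point of $E_u$ and $E_{u'}$ would satisfy both~\eqref{eq:key} and the opposite inequality.

Let $\kappa>0$, and put $Z_u=\int_{E_u}e^{H_u/\kappa}d\gamma$. By~\eqref{eq:key},
\[
\int e^{H_u/\kappa}d\gamma\ge\sum_{u'\in\Uc}\int_{E_{u'}}e^{H_u/\kappa}d\gamma\ge\sum_{u'\in\Uc}Z_{u'}.
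\]
Hence $p_u\le Z_u/\sum_{u'}Z_{u'}$, and~\eqref{eq:sum} follows.

Let $\kappa=0$. Suppose that $u\ne u'$, that $\gamma\in E_u$ maximizes $H_u$, and that $\gamma'\in E_{u'}$ maximizes $H_{u'}$. Then
\[
H_u(\gamma)\ge H_u(\gamma')>H_{u'}(\gamma')\ge H_{u'}(\gamma)>H_u(\gamma),
\]
which is impossible. So at most one of the $p_u$ equals $1$, and~\eqref{eq:sum} holds again.

Together,~\eqref{eq:samelaw} and~\eqref{eq:sum} give $\EE p_0\le1/\#\Uc$.

\smallskip
\emph{Step 5: removing the penalties.} The function $H_0$ is $H^W$ with each $F_{t_i}$ replaced by $F_{t_i}-\psi_{i,0}(\cdot-\zeta_i)$. Consider the probability measure with density $\prod_{i=1}^kg(\tau_{\zeta_i}F_{t_i})$. Under it, the potentials at different times are still independent. By~\eqref{eq:debump} and Condition A, the modified potentials have the original law, up to additive constants. Hence
\[
\EE\,\mu^W(E_T)=\EE\Big[p_0\prod_{i=1}^kg(\tau_{\zeta_i}F_{t_i})\Big].
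\]
Let $\theta=\sigma(2-h)/d\in(0,1)$. H\"older's inequality and the bound $p_0\le1$ give
\[
\EE\,\mu^W(E_T)\le(\EE p_0)^\theta\,\|g\|_{1/(1-\theta)}^k\le(\#\Uc)^{-\theta}\,\|g\|_{1/(1-\theta)}^k.
\]
By part 3 of Lemma~\ref{lm:frames}, the lemma holds with $C_0=(3\ell)^d\|g\|_{1/(1-\theta)}$.
\epf

\section{Proof of Theorem~\ref{thm:threshold}}\label{sec:thm1}

The constant $C_0$ in Lemma~\ref{lm:main} is not small. We compensate for it by observing that a path with many contacts belongs to many of the sets $E_T$.

Let $\rho=r+1$. Fix a continuous function $\chi$ with $\ONE_{\{|x|\le r\}}\le\chi(x)\le\ONE_{\{|x|\le\rho\}}$. For $m\in\N$, put
\[
\wb W_t(x)=\frac1m\chi(x-z_t),\qquad D=G^{\wb W}-G^0\ge0.
\]
Choose $\sigma\in(0,d/(2-h))$, and let $C_0$ be given by Lemma~\ref{lm:main}. For $N\in(0,\infty]$, put
\[
S(N)=\sum_{\Delta=1}^\infty\Delta^{-\sigma}e^{-\Delta/N}.
\]

\begin{lemma}\label{lm:gain}
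If $m\ge4C_0S(N)$, then $\EE\,2^D\le8C_0e^{n/N}$.
\end{lemma}

\bpf
Let $\mathcal A_k$ be the set of paths with $km\le L_\rho<(k+1)m$. For $\gamma\in\mathcal A_k$, divide the first $km$ contacts into $k$ consecutive groups of $m$, and choose one contact from each group. Each of the $m^k$ resulting sets $T$ satisfies $\gamma\in E_T$. Therefore, for every $\kappa\ge0$,
\[
m^k\mu^{\wb W}(\mathcal A_k)\le\sum_{T:\,\#T=k}\mu^{\wb W}(E_T).
\]
A set $T$ is determined by $i_*$ and by the $k$ numbers $\Delta_i$, $i\ne i_*$, whose sum is at most $n$. Hence
\[
\sum_{T:\,\#T=k}\ \prod_{i\ne i_*}\Delta_i^{-\sigma}\le(k+1)e^{n/N}S(N)^k.
\]
Lemma~\ref{lm:main} now gives
\[
\EE\,\mu^{\wb W}(\mathcal A_k)\le C_0(k+1)4^{-k}e^{n/N}.
\]
By~\eqref{eq:tangent}, $D\le\langle L_\rho\rangle_{\wb W}/m$. It follows that
\[
2^D\le\sum_{k\ge0}2^{k+1}\mu^{\wb W}(\mathcal A_k),
\]
by Jensen's inequality if $\kappa>0$, and directly if $\kappa=0$. Take expectations and use $\sum_{k\ge0}(k+1)2^{-k}=4$.
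\epf

\bpf[Proof of Theorem~\ref{thm:threshold}]
If $|W|\le\wb W$, then monotonicity gives $G^{\pm W}-G^0\le D$, and convexity gives $G^W+G^{-W}\ge2G^0$. Thus
\begin{equation}\label{eq:signed}
|G^W-G^0|\le D\qquad\text{whenever }|W|\le\wb W.
\end{equation}

Suppose that $d+h>2$. Then we can choose $\sigma>1$, so that $S(\infty)<\infty$. Fix $m\ge4C_0S(\infty)$ and put $\Lambda_0=1/(2m)$. Every defect of radius $r$ and strength $\Lambda_0$ satisfies $|2W|\le\wb W$. Lemma~\ref{lm:gain} and~\eqref{eq:signed} give
\[
\EE\,2^{|G^W-G^0|}\le8C_0.
\]
Now let $m'$, $\wb W'$, $D'$ be the corresponding objects for the radius $r'$. By~\eqref{eq:tangent}, convexity and~\eqref{eq:signed},
\[
\frac{\langle L_{r'}\rangle_W}{2m'}\le G^{W+\wb W'/2}-G^W\le\frac{G^{2W}+G^{\wb W'}}2-G^W\le\frac{D+D'}2+D.
\]
The expectation of the right-hand side is bounded by Lemma~\ref{lm:gain}. This proves part 1.

Suppose that $d=2$ and $h=0$. Choose $\sigma=1-1/p$. Then
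\[
S(N)\le\int_0^\infty x^{-\sigma}e^{-x/N}dx=\Gamma(1/p)N^{1/p}.
\]
Put $m=\lfloor1/\Lambda\rfloor\ge1/(2\Lambda)$, and define $N$ by $4C_0\Gamma(1/p)N^{1/p}=m$. Then $1/N\le C\Lambda^p$, and every defect of radius $r$ and strength $\Lambda$ satisfies $|W|\le\wb W$. By~\eqref{eq:signed}, Lemma~\ref{lm:gain} and Jensen's inequality,
\[
\EE|G^W-G^0|\le\log_2(8C_0)+\frac n{N\ln2}.
\]
This proves part 2.
\epf

The corollary also needs the easy fact that a strong defect binds. It is proved in Section~\ref{sec:aux}.

\begin{lemma}\label{lm:strong}
In the setting of Corollary~\ref{cor:transition}, for every $\kappa\ge0$ we have $e_\kappa(\Lambda)>0$ for all sufficiently large $\Lambda$.
\end{lemma}

\bpf[Proof of Corollary~\ref{cor:transition}]
The function $e_\kappa$ is finite and convex, and $e_\kappa(0)=0$. It is nonnegative on $[0,\infty)$, by monotonicity if $\eps_t\equiv1$, and by Jensen's inequality in the case of fair signs. Hence its zeros in $[0,\infty)$ form a closed interval containing $0$. By Theorem~\ref{thm:threshold}, this interval contains $[0,\Lambda_0/\max V]$. By Lemma~\ref{lm:strong}, it is bounded.
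\epf

\section{Proof of Theorem~\ref{thm:domination}}\label{sec:thm2}

For a probability measure $\nu$ on $\R^M$ and a positive function $U$, we write $\nu*U(x)=\int U(x+y)\nu(dy)$. The theorem follows from an inequality that requires no moments of $U$.

\begin{lemma}\label{lm:ratio}
Let $U$ be a positive continuous random function on $\R^M$ such that the law of $U(\cdot+y)/U(y)$ does not depend on $y$. Let $\nu$ be a centered Gaussian measure, possibly degenerate. Suppose that almost surely $\nu*U$ is finite everywhere. Then
\[
\EE\,\frac{U(0)}{\nu*U(0)}\le1.
\]
\end{lemma}

We postpone its proof to Section~\ref{sec:aux}.

\bpf[Proof of Theorem~\ref{thm:domination}]
It is enough to prove~\eqref{eq:domination} for $f=e^{-q}$, with a single nonnegative quadratic form $q$. Let
\[
U(\gamma)=\exp\Big(\frac1\kappa\sum_{t=1}^nF_t(\gamma_t)\Big),\qquad\gamma\in\R^{dn}.
\]
By Condition A, the law of $U(\cdot+y)/U(y)$ does not depend on $y\in\R^{dn}$. Since $\ln U(\gamma)=o(|\gamma|^2)$, all Gaussian convolutions of $U$ are finite and continuous.

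Let $\nu_0$ be the law of the path under $\E$. It is a centered Gaussian measure with a nondegenerate covariance matrix $\Gamma_0$. We have $f\nu_0=(\E f)\,\nu_1$, where $\nu_1$ is a centered Gaussian measure with inverse covariance $\Gamma_1^{-1}\ge\Gamma_0^{-1}$. Thus $\Gamma_0-\Gamma_1\ge0$, and $\nu_0=\nu_2*\nu_1$ for a centered Gaussian measure $\nu_2$. With $U_1=\nu_1*U$, we obtain
\[
\langle f\rangle_0=\frac{\int fU\,d\nu_0}{\int U\,d\nu_0}=(\E f)\,\frac{U_1(0)}{\nu_2*U_1(0)}.
\]
The field $U_1$ inherits the invariance of $U$. Lemma~\ref{lm:ratio} applied to $U_1$ and $\nu_2$ gives~\eqref{eq:domination}.

The class $\Mc$ is closed under products and under positive sums that converge at the origin. Expanding the exponential, we see that $\Xi_n\in\Mc$. Let $X=\kappa^{-1}\sum_tW_t(\gamma_t)$. Then $e^{\pm X}\le\Xi_n$ and $e^{(G^W-G^0)/\kappa}=\langle e^X\rangle_0$. By Jensen's inequality,
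\begin{equation}\label{eq:inverse}
\frac1{\langle e^X\rangle_0}\le\langle e^{-X}\rangle_0\le\langle\Xi_n\rangle_0.
\end{equation}
Hence $e^{|G^W-G^0|/\kappa}\le\langle\Xi_n\rangle_0$, and~\eqref{eq:comparison} follows from~\eqref{eq:domination}.

For the last claim, let $f_n=e^{-|\gamma_n|^2}$. By~\eqref{eq:inverse}, $\langle f_n\rangle_W\le\langle f_n\Xi_n\rangle_0\langle\Xi_n\rangle_0$. The Cauchy--Schwarz inequality and~\eqref{eq:domination} give
\[
\EE\sqrt{\langle f_n\rangle_W}\le\sqrt{\E(f_n\Xi_n)\,\E\,\Xi_n}.
\]
Under $\E$, the variables $\Xi_n$ increase to an integrable limit, and $f_n\to0$ almost surely because the walk is transient. By dominated convergence, the right-hand side tends to zero.
\epf

\section{Proofs of auxiliary lemmas}\label{sec:aux}

\bpf[Proof of Lemma~\ref{lm:examples}]
All three fields have stationary increments. Their suprema over unit cubes have Gaussian or Poissonian tails, with a scale that is constant in the first two cases and grows sublinearly in the third. The Borel--Cantelli lemma gives subquadratic growth, so Condition A holds. To check Condition B, note that applying a measurable map replaces a density by a conditional expectation of it, which does not increase its $L^q$ norms.

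1. Let $\mathcal R$ be the covariance. The function
\[
\psi_0(x)=c\int_{|y|\le\rho}\mathcal R(x-y)\,dy
\]
is the covariance of $F_1(x)$ with $\xi=c\int_{|y|\le\rho}F_1(y)\,dy$. By the Cameron--Martin formula, the law of $F_1+\psi_0$ has density $\exp(\xi-\EE\xi-\frac12\mathrm{Var}\,\xi)$, which has all moments. Since $\mathcal R\ge0$ and $\mathcal R>0$ near the origin, a large $c$ gives $\psi_0\ge2A$ on $\{|x|\le\rho\}$. Also $\psi_0\to0$ at infinity. Take $\psi=\psi_0-2A$.

2. Choose finitely many small balls $O_1,\dots,O_M$, with repetitions allowed, such that $\sum_j\varphi(\cdot-x_j')\ge2A$ on $\{|x|\le\rho\}$ for every choice of points $x_j'\in O_j$. Let the $x_j'$ be independent and uniform in these balls, and take $\psi=\sum_j\varphi(\cdot-x_j')-2A$. By the Mecke formula, the law of the Poisson process with these points added has a density with respect to the original law. This density is at most a constant times the $M$th power of the number of points in $\bigcup_jO_j$, so it has all moments.

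3. The spectral measure of the field is a multiple of $|k|^{-d-2\mathsf H}dk$. Let
\[
\psi_0(x)=\int_{|k|\le1}(1-\cos k\cdot x)\,|k|^{-d-h}\,dk.
\]
Its squared Cameron--Martin norm is a multiple of $\int_{|k|\le1}|k|^{-d+2(\mathsf H-h)}dk$, which is finite. By scaling, $\psi_0(x)$ lies between two positive multiples of $|x|^h$ for $|x|\ge1$. Choose $c$ so that $c\psi_0(x)\ge2A|x|^h$ for these $x$. Then $\psi=c\,(\max_{|x|\le\rho}\psi_0-\psi_0)$ satisfies~\eqref{eq:bump} for large $R$.
\epf

\bpf[Proof of Lemma~\ref{lm:frames}]
Put $\delta_i=\Delta_i^{1/(2-h)}\ge1$ and $Q_i=\ell\Z^d\cap[-\delta_i,\delta_i]^d$. Then
\[
\#Q_i=(2\lfloor\delta_i/\ell\rfloor+1)^d\ge(\delta_i/\ell)^d.
\]
For a free end, take $\Uc=Q_1\times\dots\times Q_k\times\{0\}$.

For a bridge, note that on $Q_1\times\dots\times Q_{k+1}$ the sum $\sum_iu_i$ takes at most
\[
(2(k+1)\delta_{i_*}+1)^d\le(3^{k+1}\delta_{i_*})^d
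\]
values. Take the largest set on which the sum is constant, and subtract one of its elements from all of them. This leaves the differences $u_i-u_i'$ unchanged and makes the sum zero. The resulting set has at least $(3\ell)^{-d(k+1)}\prod_{i\ne i_*}\delta_i^d$ elements.
\epf

\bpf[Proof of Lemma~\ref{lm:strong}]
In this proof, $C$ may depend on $\kappa$, but not on $n$ or $\Lambda$. For $j\in\Z^d$, let $I_j=j+[0,1]^d$ and $M_t(j)=\max_{I_j}|F_t|$. For both backgrounds, $\EE e^{M_t(j)}$ is a finite constant. We have
\[
G^0\le Cn+\max_\gamma\Big(\sum_tF_t(\gamma_t)-\tfrac12K(\gamma)\Big).
\]
With $j_0=0$, the exponential of this maximum is at most
\[
\sum_{j_1,\dots,j_n}\ \prod_{t=1}^n\exp\Big(M_t(j_t)-\tfrac14\,\mathrm{dist}(I_{j_t},I_{j_{t-1}})^2\Big).
\]
The expectation of this sum is at most $C^n$. By Jensen's inequality, $\EE G^0\le Cn$.

Choose $\delta>0$ and $x^*\in\R^d$ so that $V\ge V(0)/2$ within distance $\delta$ of $0$, and $V=0$ within distance $\delta$ of $x^*$. As in~\cite{BK10}, consider the path that sits at $0$ when $\eps_t=1$ and at $x^*$ when $\eps_t=-1$. Restricting to paths that stay within distance $\delta$ of it, we get
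\[
\EE G^W\ge\tfrac14\Lambda V(0)\,n-Cn.
\]
Therefore $e_\kappa(\Lambda)\ge\Lambda V(0)/4-C$.
\epf

\bpf[Proof of Lemma~\ref{lm:ratio}]
Let $\wb U=\nu*U$, and put $w=\min(U/\wb U,B)$ for a constant $B>0$. The field $w$ is bounded and stationary, and $w\wb U\le U$. Consider
\[
I=\EE\int w(0)w(x)\,\nu(dx).
\]
We bound $I$ from above by means of the inequality
\[
1\le\frac12\left(\frac{\wb U(x)}{\wb U(0)}+\frac{\wb U(0)}{\wb U(x)}\right).
\]
Neither $w$ nor these ratios change when $U$ is multiplied by a constant. Hence a shift by $-x$ and the symmetry of $\nu$ show that the two terms make equal contributions. It follows that
\[
I\le\EE\left[\frac{w(0)}{\wb U(0)}\int w(x)\wb U(x)\,\nu(dx)\right]\le\EE\left[\frac{w(0)}{\wb U(0)}\int U(x)\,\nu(dx)\right]=\EE w(0).
\]
On the other hand, $\nu=\nu'*\nu'$ for a centered Gaussian measure $\nu'$. By stationarity,
\[
I=\EE\left(\int w\,d\nu'\right)^2\ge(\EE w(0))^2.
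\]
Thus $\EE w(0)\le1$. Letting $B\to\infty$ finishes the proof.
\epf

\end{document}
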